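# A Non-Perturbative Gap for the Zero Modes of the Kraichnan Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The third order correlation function of the Kraichnan passive scalar consists of a forced part, with exponent $\zeta_2$, and of zero modes. Numerical and perturbative studies suggest that the zero modes are subleading. We prove this in every dimension $d\ge2$ and for every velocity exponent $0<\zeta_h<2$. More generally, we find $\delta>0$ such that, for any number of points, every zero mode growing at most like $r^{\zeta_2+\delta}$ is an explicit combination of two-point functions. Neither isotropy nor scale invariance of the mode is assumed.

---

In the Kraichnan model [1] a scalar $T$ obeys

$$\partial_tT+u\cdot\nabla T=\kappa\nabla^2T+\xi ,\tag{1}$$

where the force $\xi$ and the incompressible Gaussian velocity $u$ are white in time. The stationary $N$-point correlation functions satisfy

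$$\Big[-\kappa\sum_a\nabla_a^2+\mathcal B_N\Big]\mathcal F_N=\chi_N,\qquad \mathcal B_N=\sum_{a<b}h_{ij}(x_a-x_b)\,\partial_{a,i}\partial_{b,j},\tag{2}$$

with a source $\chi_N$ set by the forcing. We take the velocity to be scale invariant and choose units in which

$$h(y)=|y|^{\zeta_h}\Big[(1+\beta)I-\beta\,\frac{y\otimes y}{|y|^2}\Big],\qquad\beta=\frac{\zeta_h}{d-1}.\tag{3}$$

Write $\gamma=\zeta_2=2-\zeta_h$. Since $\mathcal B_N|x_a-x_b|^\gamma=-\gamma d$, a constant source is balanced by a forced solution of degree $\gamma$. This solution competes with the zero modes, the solutions of $\mathcal B_NF=0$, which are responsible for anomalous scaling [2].

Gat, L'vov, Podivilov and Procaccia [3] made the first non-perturbative study of these modes. They took $N=3$, where $\chi_3$ is the third order correlator $\mathcal D_3$ of a skewed force. They discretized the isotropic problem and located its real exponents $\zeta_3$ for $d=2,3,4$. Expansions near both ends of the range of $\zeta_h$ were developed in [4]. Balkovsky, Falkovich and Lebedev [5] argued by matched asymptotics that $\zeta_3>\zeta_2$ for small $\gamma$. They conjectured that the isotropic part of $\mathcal F_3$ scales normally for all $\gamma$. These methods cannot exclude a missed branch, or a complex one, at intermediate $\zeta_h$.

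Rigorous work has established the existence of the correlation functions and bounds on them [6]. For structure functions of order $p>2$, Drivas, Galeati and Pappalettera [7] obtained the bound $O(r^{\zeta_2})$, averaged over space and time. Bagnara and Pappalettera [8] showed that this exponent cannot be improved for general bounded initial data, and left the stationary regime open. The aim of this Letter is to prove a strict gap above $\zeta_2$, and with it the conjecture of [5].

Let $\Omega_N$ be the set of configurations of $N$ distinct points of $\mathbb R^d$, and let $\ell(x)=\max|x_a-x_b|$. A *zero mode* is a translation invariant $F\in C^2(\Omega_N)$ with $\mathcal B_NF=0$. We call $F$ *symmetric* if it is invariant under permutations of the points, as every $\mathcal F_N$ is.

**Theorem 1.** *Let $d\ge2$ and $0<\zeta_h<2$. There is $\delta=\delta(d,\zeta_h)>0$ such that, for every $N\ge2$, every zero mode with $|F|\le C(1+\ell)^{\gamma+\delta}$ has the form*

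$$F=c+\sum_ae_a\cdot x_a+\sum_{a<b}c_{ab}|x_a-x_b|^\gamma,\qquad \sum_ae_a=0,\quad\sum_{a<b}c_{ab}=0.\tag{4}$$

Averaging (4) over permutations leaves only $c$. Hence a non-constant symmetric zero mode of degree $\zeta\in\mathbb C$, with $\mathrm{Re}\,\zeta\ge0$ and bounded on $\{\ell=1\}$, satisfies

$$\mathrm{Re}\,\zeta>\zeta_2+\delta .\tag{5}$$

This holds in every angular sector. It covers the modes of [3], which are bounded functions of the triangle shape, regular at collinear configurations.

**Theorem 2.** *Let $G\in C^2(\Omega_N)$ be bounded, symmetric and translation invariant. Suppose that $\mathcal B_NG=\chi$, where $|\chi-\chi_0|\le C\ell^\alpha$ for constants $\chi_0$ and $\alpha>0$. Then there is a constant $G_0$ such that, as $\ell\to0$,*

$$G=G_0-\frac{2\chi_0}{N(N-1)\gamma d}\sum_{a<b}|x_a-x_b|^\gamma+O\big(\ell^{\gamma+\min(\alpha,\delta)}\big).\tag{6}$$

Our strategy is to test a zero mode against densities carried by the flow. Zero modes are conserved on average [9], while the positive and negative parts of a zero-mean density cancel each other. Two-point formulas control the mean square of the surviving mass, which decays like $1/t$. We show that its mean cube decays by a strictly larger power. This forces the mixed derivatives of a slowly growing mode in any three points to vanish, and what remains is a two-point problem.

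We begin with the transport of densities. Up to a positive constant,

$$h(y)=\int(1-\cos k\cdot y)\Big(I-\frac{k\otimes k}{|k|^2}\Big)\frac{dk}{|k|^{d+\zeta_h}} .\tag{7}$$

Let $u(x,dt)$ be the corresponding Brownian field pinned at the origin, with covariance $Q(x,y)\,dt$, where $Q(x,y)=h(x)+h(y)-h(x-y)$. Throughout, densities are real functions in $L^2(\mathbb R^d)$ with all absolute moments finite. There is an adapted process $K_tf$, $0\le t\le4$, linear in $f$, such that for $\varphi\in C_c^\infty$

$$d\langle K_tf,\varphi\rangle=\langle K_tf,h:\nabla\nabla\varphi\rangle\,dt+\langle K_tf,u(dt)\cdot\nabla\varphi\rangle,\qquad K_0f=f,\tag{8}$$

in the Itô sense. It preserves positivity and the integral, and does not increase the $L^2$ norm. In particular $|K_tf|\le K_t|f|$ and $\|K_tf\|_1\le\|f\|_1$.

To construct it, cut off (7) at large $|k|$. The smooth field generates a flow of volume preserving diffeomorphisms [10], by which we push $f$ forward. Remove the cutoff along one subsequence that converges weakly in $L^2(dt\,dP\,dx)$ for all $f$. The linear equation, positivity and the $L^2$ bound pass to the limit, of which we take the weakly continuous version. The integral is preserved because $|Q(x,x)|\le C(1+|x|^2)$ bounds all spatial moments uniformly in the cutoff. Such solutions go back to Le Jan and Raimond [11], and we will not need their uniqueness. A *step of duration $t$* means the application of an independent copy of $K_t$.

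For probability densities $f_1,\dots,f_N$, Itô's formula shows that $\mu_t=E\bigotimes_aK_tf_a$ solves the forward equation of the generator $\frac12\sum_{a,b}Q(x_a,x_b):\nabla_a\nabla_b$. On translation invariant functions this generator is $-\mathcal B_N$. By the superposition principle [12], a weakly continuous probability solution whose coefficients are integrable against $\mu_t\,dt$ is the family of marginals of a solution $X_t$ of the martingale problem. For each pair, $\rho=|X_a-X_b|^\gamma$ obeys

$$d\rho=\gamma d\,dt+\gamma\sqrt{2\rho}\,dw ,\tag{9}$$

with $w$ a Brownian motion. Thus $2\rho/\gamma^2$ is a squared Bessel process of dimension $2d/\gamma>2$ [9,13]. It never hits zero, and its running maximum has all moments. If $F$ is a zero mode with $|F|\le C(1+\ell)^p$, then $F(X_t)$ is a dominated local martingale. By multilinearity, for signed densities as well,

$$E\Big\langle F,\bigotimes_aK_tf_a\Big\rangle=\Big\langle F,\bigotimes_af_a\Big\rangle .\tag{10}$$

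Equation (9) also gives $E\rho_t=\rho_0+\gamma dt$ and $E\rho_t^2\le2\rho_0^2+Ct^2$. From the Bessel transition density,

$$\varepsilon^{-d}P(\rho_t\le\varepsilon^\gamma)\le Ct^{-d/\gamma},\qquad \lim_{\varepsilon\to0}\varepsilon^{-d}P(\rho_t\le\varepsilon^\gamma)=c\,t^{-d/\gamma}e^{-\rho_0/\gamma^2t}.\tag{11}$$

Now let $f=(f_1,f_2,f_3)$ be three densities of zero mean, and put $|f|=\sum_a|f_a|$. Define

$$M=\int|f|,\qquad S=\sum_a\|f_a\|_2^2,\qquad W=\iint|x-y|^{2\gamma}|f(x)||f(y)|,$$

$$Z=-\sum_a\iint|x-y|^\gamma f_a(x)f_a(y)=c\sum_a\int\frac{|\hat f_a(k)|^2}{|k|^{d+\gamma}}\,dk .\tag{12}$$

The mean of $Z$ is the decay invariant of Eyink and Xin [14]. By Cauchy–Schwarz, $0\le Z\le MW^{1/2}$ and $\langle f_a,\varphi\rangle^2\le C_\varphi Z$ for $\varphi\in C_c^\infty$. After a step of duration $t$,

$$M_t\le M,\qquad EZ_t=Z,\qquad EW_t\le2W+Ct^2M^2,\qquad ES_t\le Ct^{-1-d/\gamma}Z .\tag{13}$$

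The middle two relations follow from the moments of $\rho_t$, the zero means, and $|K_tf_a|\le K_t|f_a|$. For the last one, average the autocorrelation of $K_tf_a$ over a ball of radius $\varepsilon\to0$. By (11),

$$E\|K_tf_a\|_2^2=c\,t^{-d/\gamma}\iint e^{-|x-y|^\gamma/\gamma^2t}f_a(x)f_a(y).$$

The Fourier transform of this kernel is a multiple of a stable density, and is at most $Ct^{-1}|k|^{-d-\gamma}$ [15]. Comparison with (12) gives the claim. Since $\rho$ is Markov, (13) also holds for a succession of steps of total duration $t$.

For $f\ne0$ there is a point $x_*$, which we choose measurably in $f$, with $\int|x-x_*|^{2\gamma}|f|\le2W/M$. Splitting the mass inside and outside the ball $B(x_*,R)$ gives $M\le C(R^dS)^{1/2}+2W/(MR^{2\gamma})$. Hence $M^2\le CR^dS+4WR^{-2\gamma}$. Apply this at time $t$ with $R^\gamma=\lambda t$ and use (13). For every $\lambda>0$,

$$EM_t^2\le C\lambda^{d/\gamma}\,\frac Zt+\frac C{\lambda^2}\Big(M^2+\frac W{t^2}\Big).\tag{14}$$

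We organize the evolution in *rounds*. A round starts with a common translation of all densities, which may depend on $f$. Then come three steps, of durations $\tau$, $\sigma$ and $4-\tau-\sigma$, with $\tau,\sigma<1$ to be fixed below. Finally space is contracted by the factor $4^{1/\gamma}$, preserving mass. With primes for the values after a round,

$$M'=M_4,\qquad Z'=Z_4/4,\qquad W'=W_4/16,\qquad S'=4^{d/\gamma}S_4 .$$

Put $H=M^2+\theta W+S$. Equations (13) and (14) give

$$4EH'\le C(1+\lambda^{d/\gamma})Z+C\lambda^{-2}(M^2+W)+\theta\big(\tfrac12W+CM^2\big).$$

Choose $\theta\le1$ with $C\theta\le1/4$, and then $\lambda$ with $C\lambda^{-2}\le\theta/4$. We obtain

$$4EH'\le AZ+\tfrac34H ,\tag{15}$$

where $A$ and $\theta$ depend only on $d$ and $\zeta_h$, and not on $\tau$, $\sigma$ or the translation.

By (13) we always have $4E[M'Z']\le MZ$. The heart of the proof is that this inequality is uniformly strict unless $Z$ is small. To show it, we force part of the mass to cancel while $Z$ stays bounded below.

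**Lemma.** *The translation rule and constants $\tau,\sigma,c_0\in(0,1)$ can be chosen so that*

$$4E[M'Z']\le(1-c_0)MZ\qquad\text{whenever }Z\ge H/(8A).\tag{16}$$

*Proof.* By homogeneity we normalize $H=1$. Then $M,S\le1$, $W\le1/\theta$ and $M\ge ZW^{-1/2}\ge\theta^{1/2}/(8A)$. Consequently $\int|x-x_*|^{2\gamma}|f|$ is bounded uniformly over the class of $f$ considered.

There are finitely many $\varphi_i\in C_c^\infty$ with $|\varphi_i|\le1$, and a constant $c_1>0$, such that every $f$ in this class has

$$|\langle f_a,\varphi_i(\cdot-x_*)\rangle|\ge4c_1\quad\text{for some }a,i .\tag{17}$$

Otherwise a sequence of centered members of the class would tend weakly to zero as measures. The uniform bound on the moment of order $2\gamma$ would then give $Z\to0$, a contradiction.

Fix $a,i$ as in (17). The positive and negative parts $f_a^\pm$ have equal masses, each at least $2c_1$. By the moment bound, each has mass at least $c_1$ in $B(x_*,R)$ for a fixed $R$. Our translation rule moves $x_*$ to a fixed point at distance $R+1$ from the origin. From now on $\varphi_i$ denotes the correspondingly translated function.

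We choose $\sigma$ first. Equation (8) implies $E|\langle K_\sigma g-g,\varphi_i\rangle|^2\le C\sigma\|g\|_1^2$. Fix $\sigma$ so small that, for all $i$,

$$P\big(|\langle K_\sigma g-g,\varphi_i\rangle|>c_1\big)\le\tfrac14\qquad\text{if }\|g\|_1\le1 .\tag{18}$$

Next we choose a length $\varepsilon<1/10$. Suppose $g$ has zero mean, $\|g\|_1\le2m$, and support of diameter at most $10\varepsilon$. Equation (14) for the triple $(g,0,0)$ gives

$$E\|K_\sigma g\|_1^2\le Cm^2\big[\lambda^{d/\gamma}\varepsilon^\gamma/\sigma+\lambda^{-2}(1+\varepsilon^{2\gamma}/\sigma^2)\big].$$

Taking $\lambda$ large and then $\varepsilon$ small, independently of $m$, we get

$$P\big(\|K_\sigma g\|_1>m\big)\le\tfrac14 .\tag{19}$$

Cover $B(x_*,R)$ by a fixed family of at most $C\varepsilon^{-d}$ balls of radius $\varepsilon$ centered in it. Two of them, $B(y^\pm,\varepsilon)$, carry mass at least $2m$ of $f_a^\pm$ respectively, where $m=c_2\varepsilon^d$. We construct a field $V$ that brings these two pieces together.

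If $|y^+-y^-|\le3\varepsilon$, let $V=0$. Otherwise let $y'$ be the point of the segment $[y^+,y^-]$ at distance $3\varepsilon$ from $y^-$, put $v=y'-y^+$, and set

$$V_j(x)=\frac1{d-1}\,\partial_k\big[\vartheta(x)(v_jx_k-v_kx_j)\big].$$

Here $\vartheta$ is smooth, equals $1$ within distance $\varepsilon$ of $[y^+,y']$, and vanishes beyond distance $2\varepsilon$. The field $V$ is divergence free, equals $v$ in the inner tube, and vanishes near the origin. Let $\Phi_t$ be its flow. The map $\Phi_1$ sends both balls $B(y^\pm,\varepsilon)$ into $B(y^-,4\varepsilon)$, and it moves only a set of volume $O(\varepsilon^{d-1})$.

Let $0\le\psi\le1$ be smooth, equal to $1$ on $B(y^-,4\varepsilon)$ and supported in $B(y^-,5\varepsilon)$. Since $\|f_a\|_2\le1$ and $d\ge2$, taking $\varepsilon$ small enough ensures

$$\langle f_a^\pm,\psi\circ\Phi_1\rangle\ge2m,\qquad|\langle f_a,\varphi_i\circ\Phi_1\rangle|\ge4c_1-C\varepsilon^{(d-1)/2}\ge3c_1 .\tag{20}$$

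Only finitely many pairs $(V,\psi)$ occur.

Finally we choose $\tau$, using the change of measure familiar from support theorems [16]. We have $V(0)=0$, $k\cdot\hat V=0$ and $\int|\hat V|^2|k|^{d+\zeta_h}dk<\infty$. So $V$ lies in the Cameron–Martin space of $u$, with a finite norm $\|V\|_*$. By Girsanov's theorem there is an equivalent law $P^V$ under which $u$ acquires the drift $V/\tau$ on $[0,\tau]$, and

$$E(dP^V/dP)^2=\exp(\|V\|_*^2/\tau).$$

Insert the test function $\varphi\circ\Phi_{1-t/\tau}$ in (8). Its time derivative cancels the drift, and therefore

$$E^V|\langle K_\tau g,\varphi\rangle-\langle g,\varphi\circ\Phi_1\rangle|^2\le C_{\varphi,V}\,\tau\|g\|_1^2 .$$

By (20), for one small $\tau$ that serves all our finitely many cases, the event

$$\mathcal E=\big\{\langle K_\tau f_a^+,\psi\rangle\ge m,\ \ \langle K_\tau f_a^-,\psi\rangle\ge m,\ \ |\langle K_\tau f_a,\varphi_i\rangle|\ge2c_1\big\}$$

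has $P^V(\mathcal E)\ge1/2$. By Cauchy–Schwarz, $P(\mathcal E)\ge p=\frac14\min_V\exp(-\|V\|_*^2/\tau)>0$.

On $\mathcal E$ define

$$g^\pm=\frac{m\,\psi\,K_\tau f_a^\pm}{\langle K_\tau f_a^\pm,\psi\rangle},\qquad g=g^+-g^- .$$

Then $0\le g^\pm\le K_\tau f_a^\pm$ and $\int g^\pm=m$, so $\|K_\tau f_a-g\|_1\le\|f_a\|_1-2m$. Apply (19) to $g$ and (18) to $K_\tau f_a$ in the second step. With probability at least $p/2$, after two steps the mass is at most $M-m$ and the pairing of the $a$-th component with $\varphi_i$ is at least $c_1$ in modulus. The latter implies $Z_{\tau+\sigma}\ge c_3>0$.

On every outcome the mass does not increase, and $Z$ is a nonnegative martingale along the steps. Hence

$$4E[M'Z']\le E[M_{\tau+\sigma}Z_{\tau+\sigma}]\le MZ-\tfrac12pmc_3 .$$

Since $MZ\le\theta^{-1/2}$, this proves (16). ∎

We combine (15) and (16) as in Harris-type contraction arguments [17]. When $Z<H/(8A)$ we use the same durations and no translation. Let

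$$\Psi=M(Z+\eta H),\qquad\eta=c_0/(2A).$$

Since $M'\le M$, (15) gives $4E\Psi'\le4E[M'Z']+\eta M(AZ+\frac34H)$. If $Z\ge H/(8A)$, the right side is at most $(1-\frac12c_0)MZ+\frac34\eta MH$. If $Z<H/(8A)$, it is at most $\Psi-\frac18\eta MH$, while $\Psi\le[\eta+1/(8A)]MH$. In both cases $4E\Psi'\le4^{-\nu}\Psi$ for some $\nu=\nu(d,\zeta_h)>0$. As $\Psi\ge\eta M^3$, after $n$ rounds

$$E\,(M^{(n)})^3\le\eta^{-1}\Psi\;4^{-n(1+\nu)} .\tag{21}$$

The elapsed time is of order $4^n$, so this is the announced decay faster than $1/t$.

We can now prove Theorem 1, with $\delta=\frac12\min(\gamma\nu,\,1,\,2-\gamma)$. Let $N\ge3$, and take $f_1,\dots,f_N\in C_c^\infty$, three of them with zero mean. Subject all of them to the same rounds, with the translations determined by those three. Dilations and translations preserve zero modes, so (10) gives

$$\Big|\Big\langle F,\bigotimes_af_a\Big\rangle\Big|=\Big|E\Big\langle F(4^{n/\gamma}\,\cdot),\bigotimes_af_a^{(n)}\Big\rangle\Big|\le C\,4^{n(1+\delta/\gamma)}\int(1+\ell)^{\gamma+\delta}\,d\Lambda_n ,\tag{22}$$

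where $\Lambda_n=E\bigotimes_a|f_a^{(n)}|$. By (21) the total mass of $\Lambda_n$ is $O(4^{-n(1+\nu)})$.

Moreover, $\Lambda_n$ is dominated by the measure obtained by evolving the $|f_a|$ with the same operators. Under that measure, normalized, each pair variable has the law of $4^{-n}\rho_t$ with $t=4+\dots+4^n\le\frac43\,4^n$. All moments of $\ell$ under $\Lambda_n$ are therefore bounded uniformly in $n$. By Hölder's inequality, the integral in (22) is $O(4^{-n(1+\nu')})$ for every $\nu'<\nu$. Since $\delta<\gamma\nu$, the right side of (22) tends to zero. Choosing the zero-mean densities to be derivatives, we conclude that

$$\nabla_a\nabla_b\nabla_{b'}F=0\qquad\text{for distinct }a,b,b',\tag{23}$$

as distributions on $\mathbb R^{Nd}$. For $N=2$ there is nothing to prove at this stage.

By (23) and translation invariance, $U_{ij}=\partial_{a,i}\partial_{b,j}F$ is a distribution in $y=x_a-x_b$ alone. The derivative $\partial_kU_{ij}$ is symmetric in $(k,i)$ and in $(k,j)$, hence in all three indices. So $U_{ij}-U_{ji}$ is constant. This constant vanishes, because averages of $U$ at a large scale $R$ are $O(R^{\gamma+\delta-2})$. By the Poincaré lemma $U=-\nabla\nabla\phi_{ab}$, where $\phi_{ab}$ is $C^2$ away from the origin.

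The difference $F-\sum\phi_{ab}(x_a-x_b)$ has no mixed derivatives. Its gradient in $x_a$ depends only on $x_a$ and is translation invariant, so the difference is affine. Each $\phi=\phi_{ab}$ is bounded near $0$, because $F$ is bounded where only $x_a$ and $x_b$ approach each other. The mixed second difference of $F$ with $x_a\in\{2y,3y\}$ and $x_b\in\{0,y\}$ gives

$$\phi(3y)-2\phi(2y)+\phi(y)=O(|y|^{\gamma+\delta}),\qquad|y|\to\infty .\tag{24}$$

With $L=h:\nabla\nabla$, the equation $\mathcal B_NF=0$ becomes $\sum(L\phi_{ab})(x_a-x_b)=0$ on $\Omega_N$. Applying $\nabla_a\nabla_b$ shows that $L\phi$ is affine on the connected set $\mathbb R^d\setminus\{0\}$. For a spherical harmonic $Y_l$,

$$L(r^sY_l)=\big[s(s+d-\gamma)-(1+\beta)\,l(l+d-2)\big]\,r^{s-\gamma}Y_l .\tag{25}$$

One root of the bracket is negative and is excluded by boundedness at $0$. The other is $s_0=0$, $s_1=1$, or $s_l>2$ for $l\ge2$. The affine source adds multiples of $r^\gamma Y_0$ and $r^{1+\gamma}Y_1$.

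Now project (24) on each harmonic. We have $3^s-2\cdot2^s+1>0$ for $s>1$, and $\gamma+\delta<\min(2,1+\gamma)$. The terms $r^{1+\gamma}Y_1$ and $r^{s_l}Y_l$ with $l\ge2$ must therefore be absent. Thus $\phi_{ab}$ is an affine function plus $c_{ab}|y|^\gamma$. Translation invariance gives $\sum e_a=0$, and $\mathcal B_NF=0$ gives $\sum c_{ab}=0$. This proves Theorem 1. ∎

Theorem 2 follows by a scaling argument of the type introduced by Simon [18]. We use that $\mathcal B_N$ is elliptic on $\Omega_N$ modulo translations [6]. Indeed, by (7) its symbol vanishes at a covector $(p_a)$ with $\sum p_a=0$ only if $\sum p_a\delta_{x_a}$ is curl free, which forces $p=0$.

Subtract from $G$ the term of degree $\gamma$ in (6) and call the result $\tilde G$. Then $\mathcal B_N\tilde G=\chi-\chi_0$. Let $\omega(r)$ be the oscillation of $\tilde G$ on $\{\ell\le r\}$, and put $s=\gamma+\min(\alpha,\delta)$. Since $\omega(r)\le C(1+r^\gamma)$, the function

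$$\Theta(r)=\sup_{r'\ge r}\omega(r')/r'^s$$

is finite. It suffices to show that $\Theta$ is bounded.

If it is not, there are $r_n\to0$ with $\omega(r_n)/r_n^s\ge\Theta(r_n)/2\to\infty$. Fix $x^0\in\Omega_N$ with $\ell(x^0)=1$ and set

$$G_n(x)=\frac{\tilde G(r_nx)-\tilde G(r_nx^0)}{\omega(r_n)} .$$

These functions have oscillation $1$ on $\{\ell\le1\}$, and

$$|G_n|\le2\max(1,\ell)^s,\qquad|\mathcal B_NG_n|\le C\,\frac{r_n^{\gamma+\alpha}}{\omega(r_n)}\,\ell^\alpha=o(1)\,\ell^\alpha .$$

By interior elliptic estimates, a subsequence converges locally uniformly on $\Omega_N$ to a symmetric zero mode with the same growth bound. By Theorem 1 the limit is constant, and it vanishes at $x^0$.

It remains to control $G_n$ near fused configurations. For the diffusion with generator $-\mathcal B_N$ started at $x\in\Omega_N$, Itô's formula gives

$$G_n(x)=E_xG_n(X_1)+\int_0^1E_x(\mathcal B_NG_n)(X_t)\,dt .$$

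By (9) and (11), uniformly for $\ell(x)\le1$, all moments of $\ell(X_t)$ are bounded for $t\le1$, and $X_1$ lies with probability arbitrarily close to $1$ in a fixed compact subset of $\Omega_N$ modulo translations. So $G_n\to0$ uniformly on $\{\ell\le1\}$. This contradicts the unit oscillation and proves Theorem 2. ∎

We return to the problem of [3,5]. Let $\mathcal D_3$ be symmetric, translation invariant and $\alpha$-Hölder, and let it vanish for $\ell>L_0$. It need not be isotropic. For $\kappa\ge0$ the stationary solution of (2) is the time integral of $E_x\mathcal D_3(X_t)$ along the three-particle motion with diffusivity $\kappa$. It is bounded by $\|\mathcal D_3\|_\infty$ times the mean time that one pair spends within distance $L_0$. The radial pair generator is $r^{1-d}\partial_r\,r^{d-1}(r^{\zeta_h}+2\kappa)\partial_r$, so this time is at most

$$\frac1d\int_0^\infty\frac{\min(r,L_0)^d}{r^{d-1+\zeta_h}}\,dr<\infty,$$

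uniformly in $\kappa$. By Schauder estimates, every sequence $\kappa\to0$ has a subsequence along which the solutions converge in $C^2_{\rm loc}(\Omega_3)$. Theorem 2 applies to every such limit and gives, with $r_{ab}=|x_a-x_b|$,

$$\mathcal F_3=\mathcal F_3(0)-\frac{\mathcal D_3(0)}{3d\,\zeta_2}\big(r_{12}^{\zeta_2}+r_{23}^{\zeta_2}+r_{31}^{\zeta_2}\big)+O\big(\ell^{\,\zeta_2+\min(\alpha,\delta)}\big).\tag{26}$$

Whenever the third order input $\mathcal D_3(0)$ is nonzero, the scaling is normal, as conjectured in [5].

Three remarks delimit these results.

(i) The exponent $\zeta_2$ in Theorem 1 is attained by the zero mode $r_{12}^{\zeta_2}-r_{13}^{\zeta_2}$. The gap (5) comes from permutation symmetry, which removes these modes and the linear ones.

(ii) Reference [3] raised the possibilities that diffusivity acts as a singular perturbation, or that the physical solution is not scale invariant. Equation (26) shows that neither affects the leading small-scale variation of $\mathcal F_3$ in the limit $\kappa\to0$. It makes no such assertion about subleading terms.

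(iii) The constant $\delta$ is independent of $N$, but it comes from a compactness argument and is not explicit. We do not determine the value of $\zeta_3$, or the behavior of the gap as $\zeta_h\to2$ or $d\to\infty$.

**References**

[1] R. H. Kraichnan, Phys. Fluids **11**, 945 (1968); Phys. Rev. Lett. **72**, 1016 (1994).

[2] K. Gawędzki and A. Kupiainen, Phys. Rev. Lett. **75**, 3834 (1995); M. Chertkov, G. Falkovich, I. Kolokolov and V. Lebedev, Phys. Rev. E **52**, 4924 (1995).

[3] O. Gat, V. S. L'vov, E. Podivilov and I. Procaccia, arXiv:chao-dyn/9610016.

[4] O. Gat, V. S. L'vov and I. Procaccia, arXiv:chao-dyn/9701016.

[5] E. Balkovsky, G. Falkovich and V. Lebedev, arXiv:chao-dyn/9612017.

[6] G. Eyink and J. Xin, arXiv:chao-dyn/9605008; V. Hakulinen, arXiv:math-ph/0210001.

[7] T. D. Drivas, L. Galeati and U. Pappalettera, arXiv:2509.10211.

[8] M. Bagnara and U. Pappalettera, arXiv:2612.46979.

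[9] D. Bernard, K. Gawędzki and A. Kupiainen, arXiv:cond-mat/9706035.

[10] H. Kunita, *Stochastic Flows and Stochastic Differential Equations* (Cambridge, 1990), Ch. 4.

[11] Y. Le Jan and O. Raimond, Ann. Probab. **30**, 826 (2002).

[12] D. Trevisan, Electron. J. Probab. **21**, no. 22 (2016), Theorem 2.5.

[13] D. Revuz and M. Yor, *Continuous Martingales and Brownian Motion* (Springer, 1999), Ch. XI.

[14] G. Eyink and J. Xin, arXiv:chao-dyn/9910022.

[15] R. M. Blumenthal and R. K. Getoor, Trans. Amer. Math. Soc. **95**, 263 (1960).

[16] D. W. Stroock and S. R. S. Varadhan, Proc. Sixth Berkeley Symp. Math. Statist. Probab. **3**, 333 (1972).

[17] M. Hairer and J. C. Mattingly, Progr. Probab. **63**, 109 (2011).

[18] L. Simon, Calc. Var. Partial Differential Equations **5**, 391 (1997).
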